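# A short proof of the exact overlaps conjecture for algebraic contractions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an elementary proof of Rapaport's theorem on self-similar measures with algebraic contraction ratios and arbitrary translations. It uses only the existence of the dimension and textbook facts about mutual information. In particular, it does not use Hochman's theorems. A final section, not needed for Rapaport's theorem, extends the argument to arbitrary contraction ratios.

## 1. Introduction

Let $\varphi_j(x)=\lambda_jx+t_j$, $0\le j\le m$, be maps of $\mathbb R$ with $0<|\lambda_j|<1$. Let $p=(p_j)$ be a probability vector, and let $\omega_1,\omega_2,\dots$ be independent with law $p$. Write
$$W_n=(\omega_1,\dots,\omega_n),\qquad \varphi_{\omega_1}\circ\dots\circ\varphi_{\omega_n}(x)=R_nx+Y_n .$$
The self-similar measure $\mu$ is the law of the bounded random variable $X=\lim Y_n$. With logarithms to base 2, put
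$$\alpha=\dim\mu,\qquad \chi=-\sum_jp_j\log|\lambda_j|,\qquad h=\lim_n \tfrac1n H(R_n,Y_n).$$
The limit exists by subadditivity. The system has *no exact overlaps* if distinct words of the same length give distinct compositions. In that case $h=H(p)$.

**Theorem A.** *If $\lambda_0,\dots,\lambda_m$ are algebraic, then $\dim\mu=\min\{1,h/\chi\}$. In particular, if there are also no exact overlaps, then $\dim\mu=\min\{1,H(p)/\chi\}$.*

The second sentence is the main theorem of Rapaport [R].

### Previous proofs

Hochman [H1] treated the case in which the translations are also algebraic, using his inverse theorem for entropy. Rapaport [R] allowed arbitrary translations by a backward induction on the dimension of the ambient space. His proof uses Hochman's theorem in $\mathbb R^d$ [H2], results of Falconer and Jin on slices, Feng's lower semicontinuity of dimension, and height estimates.

In 2026, OpenAI [O] and, independently, Kittle and Kogler [KK] proved the formula for all contraction ratios. The core of both proofs is an inequality for the entropy lost when independent random variables are added. Kittle and Kogler prove it using Poisson partitions, and combine it with Hochman's theorem and variance summation. The proof in [O] concludes by entropy growth arguments. The supplement to [KK] contains an essentially self-contained 16-page proof, and an 8-page proof of Hochman's theorem. (This account of [O] and of the supplement follows the description in [KK].)

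### What is new

The dimension formula is known; the contribution here is the proof. It needs no inverse theorem, central limit theorem, entropy-loss inequality, higher-dimensional system or Diophantine lower bound. It consists of four lemmas.

1. Once we know $R_n$, and know $Y_n$ to precision $2^{-\chi n}$, the point $X$ carries only $o(n)$ further information about $Y_n$.
2. If $\alpha<1$, then adding a scaled copy of $X$ to an independent variable $Y$ cannot fully hide on which side of a cut $Y$ lies. One test function shows this.
3. Consequently, each well-placed cut of non-negligible entropy contributes a fixed amount of information.
4. For algebraic ratios, $O(n)$ cuts determine $Y_n$. This follows by counting subset sums.

Section 4 uses the first two lemmas to give a short proof of the general theorem of [O, KK] as well.

## 2. Standard facts

For $s\in\mathbb Z$ write $[x]_s=\lfloor2^sx\rfloor$ and $H_s=H([X]_s)$. The measure $\mu$ is exact dimensional [FH], so its dimension equals its entropy dimension [FLR]:
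$$H_s/s\to\alpha\in[0,1]\qquad(s\to\infty).\tag{1}$$
This is the only result from fractal geometry that we use. By construction,
$$X=Y_n+R_nX^{(n)},\tag{2}$$
where $X^{(n)}$ has law $\mu$ and is independent of $W_n$. The same holds when $n$ is a bounded stopping time.

We use the chain rules for entropy $H$ and mutual information $I$ freely. Pinsker's inequality [CT] states that $D(P\|P')\ge\frac12\|P-P'\|_1^2$. If $B$ takes finitely many values, then $I(B;Z)$ is the average divergence of the law of $Z$ given $B$ from the law of $Z$. Hence
$$I(B;Z)\ge\tfrac12\operatorname{Var}\mathbb E[f(Z)\mid B]\qquad\text{whenever }|f|\le1.\tag{3}$$

## 3. Proof of Theorem A

The first lemma is a form of Feng and Hu's projection entropy formula [FH], combined with a standard estimate from [H1]. We prove it directly.

**Lemma 1.** *Let $Q_n=(R_n,[Y_n]_{\lfloor\chi n\rfloor})$. Then*
$$H(Q_n)=\alpha\chi n+o(n)\qquad\text{and}\qquad I(W_n;X\mid Q_n)=o(n).$$

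*Proof.* Put $N=\lfloor\chi n\rfloor$ and $\Delta=[X]_N-[Y_n]_N$. The variable $R_n$ takes at most $(n+1)^{m+1}$ values, and $|\Delta|\le1+O(2^N|R_n|)$ by (2). Also $\log|R_n|$ has mean $-\chi n$ and variance $O(n)$. Therefore
$$H(R_n,\Delta)\le O(\log n)+\mathbb E\big|\chi n+\log|R_n|\big|=o(n).$$
Given $(R_n,\Delta)$, the variables $Q_n$ and $[X]_N$ determine each other. So (1) gives
$$H(Q_n)=\alpha\chi n+o(n),\qquad I(Q_n;X)\ge H(Q_n)-H(Q_n\mid[X]_N)=\alpha\chi n+o(n).$$
Since $I(W_n;X\mid Q_n)=I(W_n;X)-I(Q_n;X)$, it remains to show that $I(W_n;X)\le\alpha\chi n+2$.

Fix $n$ and let $\ell=\lceil-\log|R_n|\rceil$. Given $W_n$, the value of $[X]_s$ leaves at most two possibilities for $[X^{(n)}]_{s-\ell}$, by (2). Hence
$$I(W_n;[X]_s)=H_s-H([X]_s\mid W_n)\le 1+\mathbb E\,(H_s-H_{s-\ell}).$$
As $s\to\infty$, the left side tends to $I(W_n;X)$. By telescoping and (1), the Cesàro means of the right side tend to $1+\alpha\,\mathbb E\ell\le\alpha\chi n+2$. ∎

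The quantity $\rho$ in the next proof is a relative of Kittle's "detail" [K]. Averaging entropy over translates of the grid is a device used in [V].

**Lemma 2.** *Suppose $\alpha<1$. There is $c>0$ with the following property. Let $Y$ be independent of $X$ and take finitely many values, all in an interval of length $r$. Let $B=\mathbf 1\{Y\ge t\}$ for some $t$, and let $a\ne0$. Then*
$$I(B;Y+aX)\ge c\,r^{-2}\operatorname{Var}\mathbb E[Y\mid B].$$

*Proof.* Let $\mathcal F$ be the set of differentiable $f:\mathbb R\to[-1,1]$ whose derivative is 1-Lipschitz. Such functions satisfy $|f'|\le3$. Put
$$\rho(a)=\sup_{f\in\mathcal F}\mathbb Ef'(aX)\ge0,\qquad\lambda=\min_j|\lambda_j|.$$

*Step 1: $\limsup_{s\to\infty}\rho(2^s)\ge(1-\alpha)/2$.* Fix $s\ge1$. Let $q(x)=\mathbb P(x\le2^sX<x+1)$, let $g(x)$ be the sign of $q(x-1)-q(x)$, and set
$$f(z)=\tfrac14\int g(x)\,(1-|z-x|)_+\,dx .$$
Then $f'(z)=\frac14\big(\int_z^{z+1}g-\int_{z-1}^zg\big)$. So $f\in\mathcal F$, and
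$$\int|q(x-1)-q(x)|\,dx=4\,\mathbb Ef'(2^sX)\le4\rho(2^s).$$
A bit with probabilities $x$ and $1-x$ has entropy at least $1-|2x-1|$. Applying this to the last binary digit of $[X-u]_s$, given $[X-u]_{s-1}$, we get
$$H([X-u]_s)-H([X-u]_{s-1})\ge1-\sum_{k\in\mathbb Z}\big|q(2k+2^su)-q(2k+1+2^su)\big| .$$
The average of the sum over $u\in[0,1]$ is half the preceding integral, so it is at most $2\rho(2^s)$. Now sum over $1\le s\le S$ and use $H([X-u]_S)\le H_S+1$. This gives
$$H_S+1\ge S-2\sum_{s=1}^S\rho(2^s),$$
and the claim follows from (1).

*Step 2: $\rho(b)\le\rho(a)/\lambda$ whenever $b>|a|>0$.* Let $\tau$ be the first $n$ with $b|R_n|\le|a|$. By (2), given $W_\tau$, the variable $bX$ has the law of $y+\theta aX$, for constants $y,\theta$ with $\lambda\le|\theta|\le1$. If $f\in\mathcal F$, then $x\mapsto\operatorname{sgn}(\theta)f(y+\theta x)$ is also in $\mathcal F$. Hence $\mathbb Ef'(y+\theta aX)\le\rho(a)/|\theta|\le\rho(a)/\lambda$. Averaging over $W_\tau$ proves the claim.

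*Step 3: conclusion.* Put $\kappa=\lambda(1-\alpha)/6$. By Steps 1 and 2, $\rho(a)\ge3\kappa$ for every $a\neq0$.

After translating $Y$ and dividing $Y$ and $a$ by $r$, we may assume that $r=1$ and $0\le Y\le1$. Choose $f\in\mathcal F$ with $\mathbb Ef'(\kappa aX)\ge2\kappa$, and let
$$F(y)=\mathbb Ef\big(\kappa(y+aX)\big).$$
Since $f'$ is 1-Lipschitz, $F'\ge\kappa^2$ on $[0,1]$. We may assume that $B$ is not constant. Every value of $Y$ on $\{B=1\}$ exceeds every value on $\{B=0\}$. So the two values of $\mathbb E[F(Y)\mid B]$ differ by at least $\kappa^2$ times the difference between the two values of $\mathbb E[Y\mid B]$. Now (3), with $Z=\kappa(Y+aX)$, gives the lemma with $c=\kappa^4/2$. ∎

For a finite nonempty set $A\subset\mathbb R$, let $L(A)$ be the greatest length of a sequence $d_1,\dots,d_L$ of positive elements of $A-A$ with $d_{i+1}\le\frac23d_i$. For a singleton, $L(A)=0$.

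**Lemma 3.** *Suppose $\alpha<1$. For every $\varepsilon>0$ there is $K$ such that*
$$H(Y)\le\varepsilon L(A)+K\,I(Y;Y+aX)$$
*for every finite $A\subset\mathbb R$, every $A$-valued $Y$ independent of $X$, and every $a\ne0$.*

*Proof.* Choose an integer $k$ so large that every bit of variance at most $2/k$ has entropy at most $\varepsilon$. Put $K=9k^4/c$. We use induction on $|A|$, the case $|A|=1$ being trivial. After translating and rescaling, assume $\min A=0$ and $\max A=1$. Write $Z=Y+aX$.

Divide $[\frac13,\frac23)$ into $k$ equal intervals. One of them, say $[t,t+\frac1{3k})$, contains $Y$ with probability at most $1/k$. Let $B=\mathbf 1\{Y\ge t\}$. With $Y'$ an independent copy of $Y$,
$$\operatorname{Cov}(B,Y)=\mathbb E\big[(Y-Y')\mathbf 1\{Y'<t\le Y\}\big]\ge\frac1{3k}\Big(\operatorname{Var}B-\frac1k\Big).$$
If $H(B)>\varepsilon$, this is at least $1/(3k^2)$. In that case Lemma 2 and Cauchy–Schwarz give
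$$I(B;Z)\ge c\operatorname{Var}\mathbb E[Y\mid B]\ge c\operatorname{Cov}(B,Y)^2\ge1/K.$$
As $H(B)\le1$, in all cases
$$H(B)\le\varepsilon+K\,I(B;Z).$$

The sets $A\cap[0,t)$ and $A\cap[t,1]$ are proper subsets of $A$ of diameter at most $\frac23$. Each has $L\le L(A)-1$, since $1\in A-A$ can be put in front of any admissible sequence. Given $B$, the variable $Y$ is still independent of $X$. So by induction,
$$H(Y\mid B)\le\varepsilon(L(A)-1)+K\,I(Y;Z\mid B).$$
Add the last two inequalities and use the chain rules. ∎

**Lemma 4.** *Let $A_n$ be the set of values of $Y_n$. If the $\lambda_j$ are algebraic, then $L(A_n)=O(n)$.*

*Proof.* The span of $t_0,\dots,t_m$ over the number field $\mathbb Q(\lambda_0,\dots,\lambda_m)$ has finite dimension $D$ over $\mathbb Q$. Fix a $\mathbb Q$-basis. Each $t_j$ becomes a rational vector, and multiplication by $\lambda_j$ becomes a rational matrix. Let $q$ be a common denominator of all their entries. Since
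$$Y_n=\sum_{i=1}^n\lambda_{\omega_1}\cdots\lambda_{\omega_{i-1}}t_{\omega_i},$$
there is a constant $M$ such that all elements of $q^n(A_n-A_n)$ have integer coordinates of absolute value at most $M^n$.

Take $d_1,\dots,d_L$ as in the definition of $L(A_n)$, and let $\ell=\lfloor L/2\rfloor$. The sequence $d_2,d_4,\dots,d_{2\ell}$ more than halves at each step, so its $2^\ell$ subset sums are distinct. Counting their possible coordinates gives
$$2^\ell\le(2\ell M^n+1)^D .$$
Hence $\ell=O(n)$. ∎

**Proof of Theorem A.** By Lemma 1,
$$H(R_n,Y_n)=H(Q_n)+H(Y_n\mid Q_n)=\alpha\chi n+H(Y_n\mid Q_n)+o(n).\tag{4}$$
Thus $\alpha\le\min\{1,h/\chi\}$, and we are done if $\alpha=1$.

Suppose $\alpha<1$ and let $\varepsilon>0$. Given $Q_n$, the ratio $R_n$ is constant, while $X^{(n)}$ has law $\mu$ and is independent of $Y_n$. So Lemma 3 applies conditionally to the sum (2). Averaging over $Q_n$,
$$H(Y_n\mid Q_n)\le\varepsilon L(A_n)+K\,I(Y_n;X\mid Q_n).$$
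The last term is $o(n)$ by Lemma 1, and $L(A_n)=O(n)$ by Lemma 4. Since $\varepsilon$ is arbitrary, $H(Y_n\mid Q_n)=o(n)$. Now (4) gives $h=\alpha\chi$. ∎

**Remark.** Rapaport's statement for sets follows as usual by taking $p_j=|\lambda_j|^s$, where $\sum_j|\lambda_j|^s=1$. His auxiliary theorem, that $\dim\mu\ge\min\{1,H(p)/\chi\}$ for such systems without exact overlaps when $t_j\in\mathbb R^d$, also follows. Project by a linear functional that annihilates none of the countably many nonzero differences of values of the $Y_n$. This creates no exact overlaps and does not increase dimension.

## 4. Arbitrary contraction ratios

The proof of Theorem A is complete. We now replace Lemmas 3 and 4 to recover the general result.

**Theorem B** ([O], [KK]). *The formula $\dim\mu=\min\{1,h/\chi\}$ holds without assuming that the $\lambda_j$ are algebraic.*

Decompositions into two-point measures appear in [V]. From the 2026 proofs [O, KK] we borrow three ideas: summing local variance over scales, the small entropy of a sum of many copies, and conditioning on contraction ratios. Their entropy-loss inequality is replaced by the counting bound (5) below.

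By (4), we may assume $\alpha<1$ throughout. For a finite-valued real random variable $Y$ and $j\in\mathbb Z$, let
$$\pi_j(Y)=\max\ \mathbb P\big(2^{-j-1}<|Y-Y'|\le2^{-j}\big).$$
The maximum is over all *exchangeable* couplings, meaning that $(Y,Y')$ and $(Y',Y)$ have the same law.

**Lemma 5.** *There is $C$ such that, for every finite-valued $Y$ independent of $X$ and every $a\neq0$,*
$$H(Y)\le C\sum_j\pi_j(Y)^{1/4}\qquad\text{and}\qquad\sum_j\pi_j(Y)\le C\,I(Y;Y+aX).$$

*Proof.* Translating $Y$, and multiplying $Y$ and $a$ by a power of 2, only reindexes the $\pi_j$. So assume $0\le Y\le\frac12$. Then $\pi_j=0$ for $j\le0$.

Let $Z=Y+aX$. Let $U$ be uniform on $[0,\frac12)$ and independent of $(X,Y)$, and put $G_s=(U,[Y+U]_s)$. Then $G_0=(U,0)$, and $G_s$ determines $Y$ for large $s$. Passing from $G_s$ to $G_{s+1}$ reveals one bit $B_s=\mathbf 1\{Y\ge t\}$, with $t$ determined by $G_s$. Hence
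$$H(Y)=\sum_{s\ge0}H(B_s\mid G_s),\qquad I(Y;Z)=\sum_{s\ge0}I(B_s;Z\mid G_s).$$

*First inequality.* Let $Y'$ be a conditionally independent copy of $Y$ given $G_s$, with corresponding bit $B_s'$. The pair $(Y,Y')$ is exchangeable. If $B_s\ne B_s'$, then for some $j\ge s$ we have $2^{-j-1}<|Y-Y'|\le2^{-j}$, and $Y+U$ lies within $2^{-j}$ of $2^{-s-1}\mathbb Z$. These two events have probabilities at most $\pi_j$ and $4\cdot2^{s-j}$ respectively. So
$$\mathbb P(B_s\ne B_s')\le\sum_{j\ge s}\min\{\pi_j,\,4\cdot2^{s-j}\}\le2\sum_{j\ge s}(2^{s-j}\pi_j)^{1/2}.$$
The standard bound $H(B)\le2\sqrt{\operatorname{Var}B}$ for a bit, together with Jensen's inequality, gives
$$H(B_s\mid G_s)\le\sqrt{2\,\mathbb P(B_s\ne B_s')}\le2\sum_{j\ge s}(2^{s-j}\pi_j)^{1/4}.$$
Summing over $s$ proves the first inequality.

*Second inequality.* Let $v_s=\mathbb E\operatorname{Var}(Y\mid G_s)$, which vanishes for large $s$. Lemma 2, applied given $G_s$, yields
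$$I(Y;Z)\ge c\sum_{s\ge0}4^s(v_s-v_{s+1})\ge\frac{3c}4\sum_{s\ge0}4^sv_s .$$
Now let $(Y,Y')$ attain $\pi_{s+1}$ and be independent of $U$. Given values with $2^{-s-2}<|Y-Y'|\le2^{-s-1}$, we have $[Y+U]_s=[Y'+U]_s$ with probability at least $\frac12$. When this happens, one of $Y,Y'$ is more than $2^{-s-3}$ from the conditional mean of their common cell. By exchangeability,
$$\mathbb P\big(|Y-\mathbb E[Y\mid G_s]|>2^{-s-3}\big)\ge\pi_{s+1}/4 .$$
Thus $4^sv_s\ge\pi_{s+1}/256$, and the second inequality follows. ∎

**Lemma 6.** *For every $\varepsilon>0$ there is $K$ with the following property. Let $Y$ be independent of $X$, and suppose that all its values are subset sums of one list of $N$ real numbers. Then for all $a\ne0$,*
$$H(Y)\le\varepsilon N+K\,I(Y;Y+aX).$$

*Proof.* Let $S_k$ be a sum of $k$ independent copies of $Y$, independent of $X$. It takes at most $(k+1)^N$ values.

We claim that $\pi_j(Y)\ge1/k$ implies $\pi_j(S_k)\ge\frac12$. Take $k$ independent pairs attaining $\pi_j(Y)$. With probability at least $1-(1-1/k)^k\ge\frac12$, some pair has its gap in $(2^{-j-1},2^{-j}]$. Swap the entries of the first such pair, and do nothing if there is none. This operation is a measure-preserving involution. So the sums of the first entries before and after it form an exchangeable pair, which proves the claim.

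By the second inequality of Lemma 5 and the bound $I(S_k;S_k+X)\le H(S_k)$,
$$\#\{j:\pi_j(Y)\ge1/k\}\le2\sum_j\pi_j(S_k)\le2CN\log(k+1).\tag{5}$$

Fix an integer $J\ge1$ and write $\pi_j=\pi_j(Y)$. If $\pi_j\ge2^{-J}$, then $\pi_j^{1/4}\le2^J\pi_j$. For each $i>J$, the number of $j$ with $2^{-i}\le\pi_j<2^{1-i}$ is at most $2CN(i+1)$, by (5). Lemma 5 therefore gives
$$H(Y)\le C^22^J\,I(Y;Y+aX)+2C^2N\sum_{i>J}(i+1)2^{(1-i)/4}.$$
The series converges, so it suffices to take $J$ large in terms of $\varepsilon$. ∎

**Proof of Theorem B.** Fix $b\ge1$ and $\varepsilon>0$, and let $n$ run through the multiples of $b$. Put $T=(R_b,R_{2b},\dots,R_n)$ and $R_0=1$. Then
$$H(T)=\frac nb\,H(R_b)\le\frac nb\,(m+1)\log(b+1).$$
Given $T$, the variable $Y_n$ is a subset sum of the numbers $R_{ib}\,y$, where $0\le i<n/b$ and $y\in A_b$. This list has length at most $n(m+1)^b$.

Apply Lemma 6 to (2), conditionally on $(Q_n,T)$. Since $(Y_n,T)$ is a function of $W_n$, Lemma 1 gives
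$$I(Y_n;X\mid Q_n,T)\le I(W_n;X\mid Q_n)=o(n).$$
Hence
$$H(Y_n\mid Q_n)\le H(T)+\varepsilon n(m+1)^b+o(n).$$
By (4),
$$h\le\alpha\chi+\frac{(m+1)\log(b+1)}b+\varepsilon(m+1)^b .$$
Letting $\varepsilon\to0$ and then $b\to\infty$ gives $h\le\alpha\chi$. The reverse inequality follows from (4). ∎

## References

[CT] T. Cover and J. Thomas, *Elements of Information Theory*, 2nd ed., Wiley, 2006.

[FH] D.-J. Feng and H. Hu, Dimension theory of iterated function systems, *Comm. Pure Appl. Math.* 62 (2009).

[FLR] A.-H. Fan, K.-S. Lau and H. Rao, Relationships between different dimensions of a measure, *Monatsh. Math.* 135 (2002).

[H1] M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy, *Ann. of Math.* 180 (2014).

[H2] M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy in $\mathbb R^d$, arXiv:1503.09043.

[K] S. Kittle, Absolutely continuous self-similar measures with exponential separation, *Ann. Sci. Éc. Norm. Supér.* 57 (2024).

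[KK] S. Kittle and C. Kogler, The exact overlaps conjecture for self-similar measures on the real line, arXiv:2610.10511.

[O] OpenAI, Paper 148 in the openai/math repository, released 6 October 2026.

[R] A. Rapaport, Proof of the exact overlaps conjecture for systems with algebraic contractions, *Ann. Sci. Éc. Norm. Supér.* 55 (2022), 1357–1377; arXiv:2001.01332.

[V] P. Varjú, Absolute continuity of Bernoulli convolutions for algebraic parameters, *J. Amer. Math. Soc.* 32 (2019).
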